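\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\td}{\tilde\partial}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}

\begin{document}
\title[The wave equation and $L^p$ curvature]{The wave equation on space-times with $L^p$ curvature: the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the endpoint, how much Sobolev regularity a four-dimensional Lorentzian metric needs for scalar waves to be predictable. For $2\le p<\infty$ let $k_*(p)=(4-p+\sqrt{9p^2+4p+4})/(2p)$.

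In the first part we show that for metrics in $W^{k,p}$ with $k>k_*(p)$ the wave equation has local retarded solutions in $H^{1/2}$. Solutions of finite energy are unique, and they are the limits of the solutions for regularized metrics. These results hold below the range of energy estimates. They rest on the approximate conservation of particle number.

In the second part we construct, for every $k<k_*(p)$, metrics in $W^{k,p}$ which are smooth except at one point and for which uniqueness, resp.\ existence, fails. In the $L^2$ scale the threshold is $k=\frac12+\sqrt3$. For curvature in $L^p$ it is $p=(11+\sqrt{73})/8$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Singularities and test fields}
Space-times containing shell crossings, strings or impulsive waves have metrics which are not $C^2$. Clarke \cite{Cl} proposed to judge such singularities by their effect on test fields: a singularity is inessential if the Cauchy problem for $\Box_gu=f$ is uniquely solvable near it. His sufficient condition asks that the curvature and the squared connection be uniformly integrable along all curves with tangents in an open set of time-like directions. Vickers and Wilson \cite{VW} treated conical space-times in Colombeau's algebra. Mayerhofer \cite{Ma} extended their method to a class of static singular metrics, and Grant, Mayerhofer and Steinbauer \cite{GMS} to non-static ones.

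Two questions lie behind this work. How singular may the metric, or its curvature, be before waves cease to be predictable? And when do the solutions for regularized metrics converge to the solution for the singular one? We study both in the scale of Sobolev spaces. This scale contains the continuous Geroch--Traschen metrics \cite{GT} and the metrics with $L^p$ curvature of \cite{RT,KRSV}.

\subsection{Earlier work}
The results above, and those of Sanchez Sanchez and Vickers for Lipschitz metrics \cite{SV}, come from energy estimates. For a general metric the energy method needs $\partial g\in L^1_tL^\infty_x$. For $g\in W^{k,p}(\R^4)$ this means, up to the endpoint, $k>1+3/p$. Colombini and Lerner \cite{CL} and Colombini and M\'etivier \cite{CM} reach log-Lipschitz coefficients. Colombini, Del Santo, Fanelli and M\'etivier \cite{CDFM} prove well-posedness in $H^{1/2}\times H^{-1/2}$ for Zygmund coefficients. These hypotheses follow from a Sobolev bound only if $k\ge1+4/p$. We know of no uniqueness or existence theorem for general $W^{k,p}$ metrics with $k<1+3/p$.

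The classical counterexamples are those of Colombini, De Giorgi and Spagnolo \cite{CDS} to existence and of Colombini, Jannelli and Spagnolo \cite{CJS} to uniqueness. Their principal coefficients depend on time only and have infinite variation. They are therefore not even in $W^{1,1}_{loc}$.

\subsection{Results}
Throughout, $2\le p<\infty$ and
\[
k_*(p):=\frac{4-p+\sqrt{9p^2+4p+4}}{2p}.
\]

\begin{theorem}\label{thm:pos}
Let $g$ be a Lorentzian metric of class $W^{k,p}_{loc}$, $k>k_*(p)$, on a four-dimensional manifold, and let $x_0$ be a point.
\begin{enumerate}
\item Let $\phi\in C^1$ with $\phi(x_0)=0$ and $d\phi(x_0)$ time-like. If $u\in H^1$ solves $\Box_gu=0$ near $x_0$ and vanishes where $\phi<0$, then $u=0$ near $x_0$.
\item There is a coordinate neighborhood $U$ of $x_0$, with time function $t$, such that for each $f\in H^{-1/2}$ with compact support in $U$ the equation $\Box_gu=f$ has a solution on $U$ which vanishes for $t<\min_{\supp f}t$ and satisfies $\|u\|_{H^{1/2}(U)}\le C\|f\|_{H^{-1/2}}$.
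\end{enumerate}
\end{theorem}

Theorem \ref{thm:model} below adds the statement on regularizations. Whenever a solution of finite energy exists, it is the weak limit of the solutions for \emph{every} smooth approximation of the metric in $W^{k,p}$. In Colombeau's terminology, it is their distributional shadow.

Write the Minkowski metric as $\eta=-2\,dx^+dx^-+|dy|^2$, where $x^\pm=(t\pm x^1)/\sqrt2$ and $y\in\R^2$.

\begin{theorem}\label{thm:neg}
Let $0\le k<k_*(p)$. There is a continuous function $V$ on $\R^4$, compactly supported in $\{t\ge0\}$, smooth away from the origin and arbitrarily small in $W^{k,p}\cap L^\infty$, such that $g=\eta-V(dx^+)^2$ has the following properties.
\begin{enumerate}
\item The equation $\Box_gu=0$ has a solution $u\in C^\infty(\R^4)$ with $0\in\supp u\subset\{|(x^1,y)|\le2t\}$.
\item Let $\check g$ be the image of $g$ under $t\mapsto-t$. For each neighborhood $U$ of the origin there is $f\in C_c^\infty(U)$ such that no distribution on $U$ vanishing for $t<\min_{\supp f}t$ solves $\Box_{\check g}u=f$ on $U\setminus\{0\}$.
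\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:curv}
Let $p_*=(11+\sqrt{73})/8$, and consider metrics $g\in W^{1,2p}_{loc}$ with Riemann tensor in $L^p_{loc}$. If $p>p_*$, then Theorem \ref{thm:pos}(1) holds, and so does (2) after a $C^1$ change of coordinates. If $p<p_*$, both can fail.
\end{corollary}

The thresholds compare as follows.
\begin{center}
\begin{tabular}{l|c|c|c}
class of $g$& scaling & true threshold & energy method\\\hline
$H^k$ & $k=2$ & $k=\frac12+\sqrt3=2.232\ldots$ & $k>5/2$\\
$W^{2,p}$ & $p=2$ & $p=p_*=2.443\ldots$ & $p>3$
\end{tabular}
\end{center}
Since $k_*(p)>1$, no condition $g\in W^{1,p}$ with $p<\infty$ suffices. In particular the Geroch--Traschen class contains essential singularities in Clarke's sense.

\section{Preliminaries}

\subsection{The d'Alembertian in local coordinates}
We have $|g|^{1/2}\Box_g=P:=\partial_aA^{ab}\partial_b$, where $A^{ab}=|g|^{1/2}g^{ab}$. If $k\ge1$ and $k>4/p$, then $W^{k,p}(\R^4)$ is an algebra of H\"older continuous functions with derivatives in $L^4_{loc}$. Its elements act locally as multipliers on $L^2$ and $H^1$, hence on $H^{\pm1/2}$. Thus $Pu$ is defined for $u\in H^{1/2}_{loc}$ and depends continuously on $A$.

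\subsection{The number $k_*$}
Put $s:=k-3/p$. For $s>0$,
\begin{equation}\label{eq:kstar}
k\gtrless k_*(p)\iff p(k-1)-2\gtrless\frac{2-s}{2+s}.
\end{equation}
Indeed, equality on the right reads $ps^2+(p+2)s-2p=0$. The positive root lies in $[\sqrt3-1,1)$. Hence $\max(1,4/p)<k_*<1+3/p$.

\subsection{Frequency decomposition}
We write $x=(t,x')$, $\zeta=(\tau,\xi)$ for the dual variables, $D=-i\partial=(D_t,D')$ and $L^aL^b=L^a_tL^b_{x'}$. Let $1=\sum\Pi_\lambda$, $\lambda=1,2,4,\dots$, be a Littlewood--Paley decomposition in all four variables, and put $v_\lambda=\Pi_\lambda v$.

A \emph{block at frequency $\lambda\ge1$} is an operator $b(D/\lambda)$ with $b$ in a bounded subset of $C_c^\infty(\R^4)$. Blocks are bounded on all $L^aL^b$, also with polynomial weights in $t$. Fourier multipliers with symbols in $S^0$ are bounded on $L^rL^2$, $1<r<\infty$, by the Hilbert space valued Mikhlin theorem in $t$.

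\subsection{Two known results}
We use Tataru's Strichartz estimate \cite[Theorem 1.1]{Ta} in the following frequency-localized form.

\begin{theorem}\label{thm:ta}
Let $A$ be uniformly close to $\eta$, with $\|\partial^2A\|_{L^1L^\infty}\le\Lambda^2$ and $\Lambda\ge1$. Let $1/a+1/q=1/2$ and $a>2$. If $z$ has spatial frequencies $|\xi|\approx\lambda\ge1$, then on each unit time interval
\[
\|z\|_{L^aL^q}\lesssim\lambda^{2/a-1}\Lambda^{1/a}\big(\|\partial z\|_{L^\infty L^2}+\Lambda^{-1}\|\partial_\mu A^{\mu\nu}\partial_\nu z\|_{L^1L^2}\big).
\]
\end{theorem}

We also use Holmgren's theorem \cite[Theorem 8.6.5]{Ho}. If a distribution solves a homogeneous linear equation with analytic coefficients and vanishes on one side of a non-characteristic hypersurface, then it vanishes near that hypersurface.

\section{Description of the method}
For $s<1$ the energy is not controlled by $\|g-\eta\|_{W^{k,p}}$. The metric may contain a thin horizon of huge surface gravity, along which waves are blue-shifted. But blue shift does not change the Klein--Gordon charge of the positive frequency part of a wave, which is its particle number and is comparable to the square of its $H^{1/2}$ norm. The charge changes only through pair creation, and this requires the metric to oscillate at least as fast as the wave.

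\begin{enumerate}
\item Part A contains commutator estimates.
\item Part B bounds the dyadic pieces of a solution, in $L^q$ and away from the light cone, by its charge norm.
\item Part C estimates pair creation and proves the charge inequality.
\item Part D derives existence, uniqueness and convergence of regularizations.
\item Part E finds a source which feeds its own wave in a focusing plane wave.
\item Part F builds a shrinking wave guide from this plane wave.
\item Part G turns the sources into a perturbation of the metric and proves Theorem \ref{thm:neg}.
\end{enumerate}

The two sides of \eqref{eq:kstar} have the following meaning. Consider a wave packet of thickness $\ell$ and width $\ell^{(1+\sigma)/2}$. A guide which confines it is bounded in $W^{k,p}$ if $\sigma<(2-s)/(2+s)$. A perturbation which amplifies it is bounded in $W^{k,p}$ if $\sigma>p(k-1)-2$.

Several ideas are borrowed. Testing an equation with a Hilbert transform in time goes back to Kaplan \cite{Ka}, and the special role of $H^{1/2}$ appears in \cite{CDFM}. Guides of this kind were used by Smith and Sogge \cite{SS} and by Smith and Tataru \cite{ST} to show that Strichartz estimates lose derivatives. Parametric resonance drives the examples in \cite{CDS,CJS}. Prescribing a solution and then solving for the coefficients is the method of Pli\'s \cite{Pl}.

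\section{The assumptions}\label{sec:ass}
In Parts A--D we fix $k>k_*(p)$. Lowering $k$, we may assume $\frac12<s<1$. Put
\[
\sigma=\frac{2-s}{2+s},\qquad q=\frac{2p}{p-1}.
\]
By \eqref{eq:kstar} we can fix $r\in[4,\infty)$ so large that
\begin{equation}\label{eq:exp}
\beta:=s-\frac12-\frac1r>0,\qquad 1+2\delta<k,\quad\text{where }\delta:=\frac{2+\sigma}{2p}+\frac1r.
\end{equation}
We work on $\R^4$ with $A=\eta+h$ and a small $\eps>0$, under the assumption
\begin{itemize}
\item[(H)] $h$ is real and symmetric, has compact support in $\{|x|<2\}$, and $\|h\|_{W^{k,p}}\le\eps$.
\end{itemize}
Locally this is no restriction. Choose coordinates with $g(0)=\eta$ and a cut-off $\chi$ equal to $1$ on the unit ball. Since $k>4/p$, the function $\chi(x)(A(\varrho x)-\eta)$ tends to $0$ in $W^{k,p}$ as $\varrho\to0$.

From (H) we get $\|h\|_\infty\lesssim\eps$. Using the compact support and Bernstein's inequality in $x'$, we also get
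\begin{equation}\label{eq:h}
\|\jp t^2h_\nu\|_{L^p}\lesssim\eps\nu^{-k},\qquad
\|\partial^\alpha h_\nu\|_{L^1L^\infty\cap L^2L^\infty}\lesssim\eps\nu^{|\alpha|-s}.
\end{equation}
Solutions and their derivatives will be measured in the norms
\[
\|v\|_\X=\|\jp D^{1/2}v\|_{L^rL^2},\qquad\|G\|_\Y=\|\jp D^{-1/2}G\|_{L^rL^2}.
\]
Bernstein's inequality in $t$ gives
\begin{equation}\label{eq:bern}
\|G_\lambda\|_{L^\infty L^2}\lesssim\lambda^{1/2+1/r}\|G\|_\Y.
\end{equation}

\section{Commutator estimates (Part A)}

\begin{lemma}\label{lem:comm}
Let $B$ be a block at frequency $\lambda$.
\begin{enumerate}
\item If $2\le a\le\infty$ and $1/\bar a=1/a+1/2$, then
$\|[h,B]G\|_{L^{\bar a}L^2}\lesssim\eps\lambda^{-s}\|G\|_{L^aL^2}$.
The same holds with $\Pi_{\le\nu}h$ in place of $h$.
\item $\|[h,B]G\|_{L^2}\lesssim\eps\lambda^{-\beta}\|G\|_\Y$.
\item $\|hG\|_\Y\lesssim\eps\|G\|_\Y$.
\end{enumerate}
\end{lemma}

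\begin{proof}
(1) By \eqref{eq:h} and $0<s<1$ we have $\|h-h(\cdot-z)\|_{L^2L^\infty}\lesssim\eps|z|^s$, and likewise for $\Pi_{\le\nu}h$. Integrate this against the kernel of $B$, which satisfies $\int|B(z)||z|^sdz\lesssim\lambda^{-s}$.

(2) For $\Pi_{\le C\lambda}G$ use (1) with $a=\infty$, and \eqref{eq:bern}. If $\mu>C\lambda$ and $C$ is large, then $BG_\mu=0$, and only the pieces $h_\nu$ with $\nu\approx\mu$ contribute to $B(hG_\mu)$. By \eqref{eq:h} and \eqref{eq:bern} this term has $L^2$ norm $\lesssim\eps\mu^{-\beta}\|G\|_\Y$. Now sum over $\mu$.

(3) Write $\jp D^{-1/2}h\jp D^{1/2}=h+\jp D^{-1/2}[h,\jp D^{1/2}]$. The operator $\jp D^{1/2}$ is a sum of blocks with coefficients $\lambda^{1/2}$. By (1) and $s>1/2$, the commutator maps $L^rL^2$ to $L^{\bar r}L^2$ with norm $O(\eps)$. The kernel of $\jp D^{-1/2}$ has $L^1_{x'}$ norm $O(|t|^{-1/2})$. So it maps $L^{\bar r}L^2$ to $L^rL^2$, by the Hardy--Littlewood--Sobolev inequality in $t$.
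\end{proof}

\section{Bounds on dyadic pieces via the charge norm (Part B)}
In Parts B and C let $h$ be smooth, let $f\in C_c^\infty$ be real, and let $u$ be the retarded solution of $Pu=f$. No constant will depend on higher norms of $h$. Put
\[
v=e^{-t}u,\qquad\tilde f=e^{-t}f,\qquad\td_a=e^{-t}\partial_ae^t.
\]
Then $v$ is a Schwartz function and $\td_a(A^{ab}\td_bv)=\tilde f$. We abbreviate
\[
N=\|v\|_\X,\qquad N_f=\|\tilde f\|_{H^{-1/2}}.
\]
Note that $\|\td v\|_\Y\lesssim N$. For any Fourier multiplier $B$,
\begin{equation}\label{eq:loc}
\td_a(A^{ab}\td_bBv)=B\tilde f+\td_a[h^{ab},B]\td_bv.
\end{equation}
The flat operator $\eta^{ab}\td_a\td_b$ has the symbol $(\tau-i)^2-|\xi|^2$, which has no real zeros.

Fix a real symbol $m\in S^0$, supported in $\{|\zeta|\ge1,\ \frac13\le\tau/|\xi|\le3\}$ and equal to $1$ on $\{|\zeta|\ge2,\ \frac12\le\tau/|\xi|\le2\}$. The \emph{positive frequency part} of $v$ is $w=m(D)v$. Call a symbol $e\in S^0$ \emph{off-cone} if it vanishes for all large $\zeta$ with $0.9\le|\tau|/|\xi|\le1.1$. Since $v$ is real,
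\begin{equation}\label{eq:split}
v=w+\bar w+e_0(D)v,
\end{equation}
where $e_0(\zeta)=1-m(\zeta)-m(-\zeta)$ is off-cone.

\begin{lemma}\label{lem:ell}
If $e$ is off-cone and $\eps$ is small, then $\|e(D)v_\lambda\|_{H^1}\lesssim\lambda^{-\beta}(N_f+\eps N)$.
\end{lemma}

\begin{proof}
Let $B=e(D)\Pi_\lambda$ and $z=Bv$. On the support of $e$ the flat symbol has modulus $\gtrsim\jp\zeta^2$. So \eqref{eq:loc} gives
\[
\|z\|_{H^1}\lesssim\|B\tilde f\|_{H^{-1}}+\|[h,B]\td v\|_{L^2}+\|h\td z\|_{L^2}.
\]
The first term is $O(\lambda^{-1/2}N_f)$, and $\beta<1/2$. Lemma \ref{lem:comm}(2) bounds the second term. The third is absorbed on the left.
\end{proof}

\begin{lemma}\label{lem:str}
$\|\jp t^{-1}v_\lambda\|_{L^q}+\|\jp t^{-1}w_\lambda\|_{L^q}\lesssim\lambda^{\delta-1/2}(N+N_f)$.
\end{lemma}

\begin{proof}
By Bernstein's inequality and Lemma \ref{lem:ell},
\[
\|e_0(D)v_\lambda\|_{L^q}\lesssim\lambda^{2/p-1-\beta}(N+N_f).
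\]
The exponent is at most $\delta-\frac12$, because $s>1/p$. By \eqref{eq:split} it remains to treat $w_\lambda=Bv$, where $B=m(D)\Pi_\lambda$.

Let $\nu=\lambda^{2/(2+s)}$, $h^\flat=\Pi_{\le\nu}h$ and $A^\flat=\eta+h^\flat$. By \eqref{eq:h},
\[
\|\partial^2A^\flat\|_{L^1L^\infty}\lesssim\nu^{2-s}=\lambda^{2\sigma},\qquad
\|h-h^\flat\|_{L^2L^\infty}\lesssim\nu^{-s}=\lambda^{\sigma-1}.
\]
From \eqref{eq:loc} we obtain
\[
\td(A^\flat\td w_\lambda)=B\tilde f+\td\big([h,B]\td v-(h-h^\flat)\td w_\lambda\big).
\]
The left side has frequencies $\lesssim\lambda$, so the outer derivative on the right costs a factor $\lambda$. Lemma \ref{lem:comm}(2), \eqref{eq:bern} and $1-s\le\sigma$ now give
\[
\|\td(A^\flat\td w_\lambda)\|_{L^2}\lesssim\lambda^{\sigma+1/2+1/r}(N+N_f).
\]
On a unit interval $I=[t_0,t_0+1]$ apply Theorem \ref{thm:ta} to $e^{t-t_0}w_\lambda$, with $a=2p$ and $\Lambda\approx\lambda^\sigma$. Together with \eqref{eq:bern} it yields
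\[
\|w_\lambda\|_{L^{2p}(I)L^q}\lesssim\lambda^{1/p-1+\sigma/(2p)}\lambda^{1/2+1/r}(N+N_f)=\lambda^{\delta-1/2}(N+N_f).
\]
Since $2\le q\le2p$, H\"older's inequality and summation over $I$ finish the proof.
\end{proof}

\section{The charge inequality (Part C)}
With $J^a=A^{ab}\td_bv$, define the charge
\[
Q(t)=-\Imm\int_{\R^3}m(D)J^0\;\bar w\,dx'.
\]
We have $\td_aJ^a=\tilde f$ and $m(D)J^a=A^{ab}\td_bw+[m(D),h^{ab}]\td_bv$. Moreover $A^{ab}\td_bw\,\overline{\td_aw}$ is real. Integration by parts in $x'$ therefore gives the exact identity
\begin{equation}\label{eq:charge}
Q'+2Q=-\Imm\int m(D)\tilde f\;\bar w\,dx'-\Imm I,\qquad
I(t):=\int[m(D),h^{ab}]\td_bv\;\overline{\td_aw}\,dx'.
\end{equation}
The term $I$ describes pair creation.

\begin{lemma}\label{lem:pair}
$\|I\|_{L^1(\R)}\lesssim\eps(N+N_f)^2$.
\end{lemma}

\begin{proof}
Decompose the three factors into $h_\nu$, $v_\lambda$ and $w_\mu$. The function $w_\mu$ has \emph{spatial} frequencies $|\xi|\approx\mu$. Fix a large constant $C_1$ and then a small constant $c$.

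\emph{Case 1: $\nu\ge c\max(\lambda,\mu)$.} We estimate the two terms of the commutator separately. In the term $m(D)(h_\nu\td v_\lambda)$ we may insert a spatial cut-off to $|\xi|\approx\mu$, which turns $m(D)$ into a block at frequency $\mu$. Since $1/p+2/q=1$, H\"older's inequality, \eqref{eq:h} and Lemma \ref{lem:str} bound both terms in $L^1(\R)$ by a constant times
\[
\eps\nu^{-k}(\lambda\mu)^{1/2+\delta}(N+N_f)^2.
\]
This is summable over $\lambda,\mu\le\nu/c$ and over $\nu$, because $k>1+2\delta$.

\emph{Case 2: $\nu<c\max(\lambda,\mu)$, and $\lambda>C_1\mu$ or $\mu>C_1\lambda$.} The spatial frequencies of $[m(D),h_\nu]\td v_\lambda$ have size $\approx\lambda$ in the first situation and are $\ll\mu$ in the second. So the integral vanishes for each $t$.

\emph{Case 3: $\nu<c\max(\lambda,\mu)$ and $C_1^{-1}\le\lambda/\mu\le C_1$.} Let $h_<$ be the sum of these $h_\nu$. Its frequencies are $O(cC_1\lambda)$. Choose an off-cone symbol $e_1$ such that $1-e_1$ is supported in $\{0.8\le|\tau|/|\xi|\le1.2\}$. At high frequencies $m$ is locally constant on a conic neighborhood of this set. So, for $c$ small, $[m(D),h_<]$ annihilates $(1-e_1)(D)\td v_\lambda$. Hence
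\[
[m(D),h_<]\td v_\lambda=[B,h_<]\td e_1(D)v_\lambda
\]
for a block $B$ at frequency $\lambda$. By Lemma \ref{lem:comm}(1) with $a=2$ and Lemma \ref{lem:ell}, this has $L^1L^2$ norm $\lesssim\eps\lambda^{-s-\beta}(N+N_f)$. By \eqref{eq:bern}, $\|\td w_\mu\|_{L^\infty L^2}\lesssim\lambda^{1/2+1/r}N$. The product is $O(\eps\lambda^{-2\beta}(N+N_f)^2)$, which is summable.
\end{proof}

\begin{proposition}\label{prop:apriori}
There are $\eps_0,C>0$, depending only on $k$ and $p$, such that for all smooth $h$ satisfying \textup{(H)} with $\eps\le\eps_0$,
\[
\|e^{-t}u\|_\X\le C\|e^{-t}f\|_{H^{-1/2}}.
\]
\end{proposition}

\begin{proof}
The first term on the right of \eqref{eq:charge} has $L^{\bar r}(\R)$ norm $\lesssim N_fN$, and $\bar r\le r/2$. We solve \eqref{eq:charge} by convolution with $e^{-2t}1_{t>0}$. Young's inequality and Lemma \ref{lem:pair} give
\begin{equation}\label{eq:Q}
\|Q\|_{L^{r/2}}\lesssim N_fN+\eps(N+N_f)^2.
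\end{equation}

Next we show that $Q$ controls $w$. The flat operator factors as $(D_t-i-|D'|)(D_t-i+|D'|)$, and the second factor is elliptic on $\supp m$. Also $J^0=-i(D_t-i)v+h^{0b}\td_bv$. Therefore
\[
Q(t)=\big\||D'|^{1/2}w(t)\big\|_{L^2}^2+\Ree\int R\,\bar w\,dx',
\]
where
\[
R=(D_t-i+|D'|)^{-1}m(D)\big(\tilde f-\td_a(h^{ab}\td_bv)\big)+i\,m(D)(h^{0b}\td_bv).
\]
On $\supp m$ we have $|\xi|\approx\jp\zeta$. So Mikhlin's theorem, Lemma \ref{lem:comm}(3) and the embedding $H^1\subset L^rL^2$ give
\[
\||D'|^{-1/2}R\|_{L^rL^2}\lesssim N_f+\eps N,\qquad\||D'|^{1/2}w\|_{L^rL^2}\approx\|w\|_\X\lesssim N.
\]
With \eqref{eq:Q} we obtain $\|w\|_\X^2\lesssim N_fN+\eps(N+N_f)^2$.

By Bernstein's inequality in $t$ and Lemma \ref{lem:ell},
\[
\|e_0(D)v\|_\X\lesssim\sum_\lambda\|e_0(D)v_\lambda\|_{H^1}\lesssim N_f+\eps N.
\]
Now \eqref{eq:split} yields $N^2\lesssim N_fN+N_f^2+\eps N^2$. Since $N<\infty$, the claim follows for small $\eps$.
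\end{proof}

\section{Existence, uniqueness and dependence on the regularization (Part D)}

\begin{theorem}\label{thm:model}
Let $h$ and a sequence of smooth $h_n$ satisfy \textup{(H)} with $\eps\le\eps_0$, and let $h_n\to h$ in $W^{k,p}$. Let $f\in H^{-1/2}$ have compact support, and let $u_n$ be the retarded solution of $\partial_a(\eta+h_n)^{ab}\partial_bu_n=f$.
\begin{enumerate}
\item The sequence $(u_n)$ is bounded in $H^{1/2}_{loc}$ by a multiple of $\|e^{-t}f\|_{H^{-1/2}}$. Each weak limit point solves $Pu=f$ and vanishes for $t<\min_{\supp f}t$.
\item If $u\in H^1(\{t<t_1\})$ has bounded support and solves $Pu=f$ for $t<t_1$, then $u_n\to u$ in $\mathcal D'(\{t<t_1\})$. In particular there is at most one such $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Proposition \ref{prop:apriori} extends to such $f$ by density, and $\X\subset H^{1/2}_{loc}$. We can pass to the limit in the equation because $h_n\to h$ as multipliers on $H^{-1/2}$.

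(2) Let $\varphi\in C_c^\infty$ be supported in $\{t\le t_2\}$, where $t_2<t_1$. Let $\psi_n$ be the advanced solution for $h_n$ with source $\varphi$, so that $\jp{u_n,\varphi}=\jp{f,\psi_n}$. Apply Proposition \ref{prop:apriori} with time reversed. It shows that every subsequence has a further subsequence along which $e^t\psi_n\rightharpoonup e^t\psi$ in $\X$. Here $P\psi=\varphi$ and $\supp\psi\subset\{t\le t_2\}$. It suffices to prove $\jp{f,\psi}=\jp{u,\varphi}$.

Take $\chi=\chi(t)$ equal to $1$ near $\{t\le t_2\}$ and supported in $\{t<t_1\}$. Put $\tilde u=\chi u$. Then $P\tilde u=\chi f+F$, where $F$ is compactly supported in $\{t>t_2\}$. Let $\tilde\psi\in\X$ be the product of $\psi$ with a compactly supported cut-off equal to $1$ near $\supp\chi\cap\supp u$. With $B=\Pi_{\le\lambda}$,
\[
\jp{\chi f+F,B\tilde\psi}=\jp{\tilde u,BP\tilde\psi}-\jp{\partial_a\tilde u,[h^{ab},B]\partial_b\tilde\psi}.
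\]
Let $\lambda\to\infty$. If a compactly supported distribution vanishes on an open set, its image under $B$ tends to $0$ in $C^\infty$ there. So the left side tends to $\jp{f,\psi}$, and the first term on the right tends to $\jp{u,\varphi}$. The last term is $O(\lambda^{-\beta})$ by Lemma \ref{lem:comm}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Statement (2) follows from the reduction in Section \ref{sec:ass} and Theorem \ref{thm:model}(1).

For (1), let $\phi$ first be smooth. In coordinates centered at $x_0$, take a positive multiple of $\phi+|x|^2$ as the time $t$. Choose the other coordinates so that $g(0)=\eta$, and rescale so that (H) holds. Near the origin, the set $\supp u\cap\{t\le t_1\}$ shrinks to at most the origin as $t_1\downarrow0$. For small $t_1>0$, extension by zero therefore gives a solution as in Theorem \ref{thm:model}(2) with $f=0$. Hence it vanishes.

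Now let $\phi\in C^1$. Choose coordinates with $x_0=0$ and $d\phi(0)=dt$, and suppose $0\in\supp u$. On $\supp u$ we have $t\ge-o(|x|)$. Fix a small $\theta>0$ and then a small $\varrho>0$. The function $t+\theta|x|^2/\varrho$ attains its minimum over $\supp u\cap\{|x|\le\varrho\}$ in the open ball, and its differential there is time-like. This contradicts the smooth case.
\end{proof}

\section{A source which feeds its own wave (Part E)}
The notation of Parts A--D is now released. The metric $\eta-V(dx^+)^2$ has determinant $-1$, and its d'Alembertian is
\[
L_V=-2\partial_+\partial_-+\partial_-V\partial_-+\Delta_y.
\]
Suppose that $L_{V_0}u=\partial_-F$ and that $\partial_-u\ne0$ on $\supp F$. Then
\begin{equation}\label{eq:reverse}
L_Vu=0\qquad\text{for }V=V_0-F/\partial_-u.
\end{equation}
So we need sources whose own wave has $\partial_-u\neq0$ on their support. We first find one for the plane wave operator
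\[
L_*=-2\partial_T\partial_Z+|Y|^2\partial_Z^2+\Delta_Y,\qquad(T,Z,Y)\in\R\times\R\times\R^2.
\]
After Fourier transformation in $Z$, the equation $L_*\Psi=0$ becomes $\partial_T\hat\Psi=\frac i{2\xi}H_\xi\hat\Psi$, where $H_\xi=-\Delta_Y+\xi^2|Y|^2$. The eigenvalues of $H_\xi$ are $2|\xi|,4|\xi|,\dots$. So the propagator $\mathcal U(T)=\exp(iTH_\xi/2\xi)$ has period $2\pi$. It preserves real functions.

For an integer $M\ge0$ and a real $G\in C_c^\infty(\R_T;\mathcal S(\R^3))$ put $F=\partial_Z^MG$ and
\[
\Phi[G]=-\frac12\int_{-\infty}^T\mathcal U(T-T')F(T')\,dT',\qquad
\Psi[G]=-\frac12\int_{-\infty}^\infty\mathcal U(T-T')F(T')\,dT'.
\]
Then $L_*\Phi=\partial_ZF$. The function $\Psi$ is $2\pi$-periodic in $T$, and $\Phi=\Psi$ once the source has ended.

\begin{lemma}\label{lem:decay}
For each $N$ there is $M$ such that $\Phi[G]$ and $\Psi[G]$ are $C^N$, and their derivatives of order $\le N$ are $O((1+|Z|+|Y|)^{-N})$ uniformly in $T$. In the corresponding norm they depend continuously on $G$.
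\end{lemma}

\begin{proof}
In the variable $Y'=|\xi|^{1/2}Y$ the propagator is $e^{\pm iTH_1/2}$. This is a periodic group of continuous operators on $\mathcal S(\R^2)$, and it depends on $\xi$ only through its sign. Let $M=0$ for the moment. Then each derivative of $\hat\Phi$ or $\hat\Psi$ in $(T,\xi,Y)$, multiplied by a power of $|Y|$, decreases rapidly as $|\xi|\to\infty$ and is $O(|\xi|^{-C})$ as $\xi\to0$. Here $C$ depends only on the order and the power. For large $M$, the factor $(i\xi)^M$ removes the singularity at $\xi=0$ from any finite number of these expressions. Now invert the Fourier transform.
\end{proof}

Fix $Y_0$ with $|Y_0|=5$, and let
\[
\K=\{|T|\le100,\ |Z+T|\le1,\ |Y-Y_0|\le1\}.
\]

\begin{proposition}\label{prop:source}
Let $N\ge1$ and let $M$ be as in Lemma \ref{lem:decay}. There is $G\in C_c^\infty(\operatorname{int}\K)$ such that $\partial_Z\Psi[G]>0$ on $\K$.
\end{proposition}

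\begin{proof}
Suppose not. By the Hahn--Banach theorem there is a positive measure $\mu\ne0$ on $\K$ such that the distribution
\[
\omega(G)=\int\partial_Z\Psi[G]\,d\mu
\]
vanishes in $\operatorname{int}\K$. It is $2\pi$-periodic in $T$. It solves $L_*\omega=0$, because $\Psi[L_*G]=0$ and $L_*$ is formally self-adjoint.

\emph{Step 1: $\omega=0$.} Let $\phi=Z+T+T^2/100+100|Y-Y_0|^2$. On the compact set $\mathcal R=\{Z+T\ge0,\ \phi\le100\}$ we have $|T|\le100$ and $|Y-Y_0|\le1$. Hence
\[
-2\phi_T\phi_Z+|Y|^2\phi_Z^2+|\nabla_Y\phi|^2\ge-6+16>0\quad\text{on }\mathcal R,
\]
so the level sets of $\phi$ are non-characteristic. Suppose that $\phi$ has a minimum $<100$ on $\mathcal R\cap\supp\omega$. At a minimum point $|T|<100$ and $|Y-Y_0|<1$. Since $\omega=0$ in $\operatorname{int}\K$, we have $Z+T\ge1$ there. So the point is interior to $\mathcal R$, which contradicts Holmgren's theorem.

It follows that $\omega=0$ on $\{|T|<4,\ 4<Z<5,\ |Y-Y_0|<\frac12\}$. By periodicity the restriction on $T$ can be dropped. Each Fourier coefficient of $\omega$ in $T$ solves an equation with principal part $|Y|^2\partial_Z^2+\Delta_Y$. On the connected set $\{Y\ne0\}$ this equation is elliptic with analytic coefficients. Hence $\supp\omega\subset\{Y=0\}$. The hyperplane $\{Y_1=0\}$ is non-characteristic, so $\omega=0$.

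\emph{Step 2: contradiction.} By continuity, $\omega(G)=0$ for all $G\in C_c^\infty(\R;\mathcal S)$. For $\alpha\in C_c^\infty(0,\infty)$ consider the solution
\[
\Psi_0=\Ree\int\alpha(\xi)e^{i(\xi Z+T)}e^{-\xi|Y|^2/2}\,d\xi.
\]
It equals $\partial_Z\Psi[G]$ for $G=-2\theta(T)\partial_Z^{-M-1}\Psi_0$, where $\theta\in C_c^\infty$ and $\int\theta=1$. Thus $\int\Psi_0\,d\mu=0$. Letting $\alpha$ tend to the Dirac mass at $\xi=1$, we get $\int\cos(Z+T)e^{-|Y|^2/2}d\mu=0$. But the integrand is positive on $\K$.
\end{proof}

\section{The wave guide (Part F)}

\subsection{Parameters}
It suffices to prove Theorem \ref{thm:neg} for $k$ slightly below $k_*$. Then $\frac12<s<1$ and $k<3$. By \eqref{eq:kstar} we can choose $\sigma\in(0,1)$ with
\begin{equation}\label{eq:sigma}
p(k-1)-2<\sigma<\frac{2-s}{2+s}.
\end{equation}
For a small $\gamma>0$ and $n\ge1$ put
\[
\ell_n=n^{-1/\sigma},\quad\kappa_n=n^{1+\gamma},\quad b_n=(\ell_n/\kappa_n)^{1/2},\quad R_n=n^\gamma b_n,\quad a_n=e^{-n^\gamma}.
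\]
These are the thickness of the packet, its refocusing frequency, its width, the radius of the guide, and the strength of the $n$th source. We take $\gamma$ so small that
\begin{equation}\label{eq:order}
\ell_n\le b_n,\qquad\kappa_nR_n\le n^{-\gamma},
\end{equation}
and that the two sequences
\begin{equation}\label{eq:cost}
\kappa_n^2R_n^{2-s}\qquad\text{and}\qquad n^{2\gamma}\ell_n^{1-k+(2+\sigma)/p}
\end{equation}
are negative powers of $n$. This is possible because for $\gamma=0$ the last two requirements are exactly \eqref{eq:sigma}.

The remaining choices are made in this order: a large $N$; a source $F=\partial_Z^MG$ from Proposition \ref{prop:source}, with its functions $\Phi$ and $\Psi$; a large power of two $d_0$. No constant depends on $d_0$.

\subsection{The metric}
Let $d$ range over the powers of two. Choose a partition of unity $\theta_d(T)\ge0$ on $T\le-8$, with uniformly bounded derivatives and $\supp\theta_d\subset[-4\pi d-1,-2\pi d+1]$. Define
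\[
\rho=\sum_d\kappa_d^{-1/2}\theta_d,\qquad x^+(T)=\int_{-\infty}^T\rho^2\,dT'.
\]
On $\supp\theta_d$ we have $\rho^{-2}\approx\kappa_d$ and $x^+\approx d^{-\gamma}$. We regard $T$ and $\rho$ as functions of small $x^+>0$, and denote $\partial_+$ by a prime. Put
\[
K=\rho^{-4}-\frac{\rho''}\rho,\qquad Z=x^--\frac{\rho'}{2\rho}|y|^2,\qquad Y=\frac y\rho.
\]
The chain rule gives the lens transformation (cf.\ Niederer \cite{Ni})
\begin{equation}\label{eq:lens}
L_{K|y|^2}\big(\rho^{-1}\Phi(T,Z,Y)\big)=\rho^{-3}(L_*\Phi)(T,Z,Y).
\end{equation}

Let $\chi\in C_c^\infty(\R^3)$ be non-negative, equal to $1$ on the ball of radius $2$, and supported in the ball of radius $3$. The guide is
\[
V_0=\sum_{d\ge d_0}V_{0,d},\qquad V_{0,d}=K|y|^2\,\theta_d\;\chi\Big(\frac{x^-}{R_d}-x^+,\frac y{R_d}\Big).
\]
For large $d_0$ we have $0<x^+\le1$ on all these supports. The factor $\chi$ equals $1$ where $|(x^-,y)|\le R_d$, and vanishes where $|(x^-,y)|\ge4R_d$. The supports lie in $\{t>0\}$ and shrink to the origin. Since $\kappa_d\le1/R_d$,
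\begin{equation}\label{eq:V0}
|\partial^\alpha V_{0,d}|\lesssim\kappa_d^2R_d^{2-|\alpha|}.
\end{equation}
In particular $V_0$ is uniformly small.

\subsection{Energy inequalities in the guide}
Put $t_d=x^+(-2\pi d)/\sqrt2$ and $\|z\|_{J,t}=\sum_{|\alpha|\le J}\|\partial^\alpha z(t)\|_{L^2}$, where time derivatives are included.

\begin{lemma}\label{lem:energy}
For each $J\ge1$ there is $C_J$ with the following property. If $d\ge d_0/2$ and $t_{2d}\le t'\le t''\le t_d$, then every $z\in C^{J+2}$ with compact support in space satisfies
\[
\|z\|_{J,t''}\le d^{C_J}\Big(\|z\|_{J,t'}+\sup_{t'\le t\le t''}\|L_{V_0}z\|_{J,t}\Big).
\]
\end{lemma}

\begin{proof}
On the support of $V_{0,d}$ we have $x^+=\sqrt2\,t+O(R_d)$. We split $[t_{2d},t_d]$ into two end intervals of length $O(1/\kappa_d)$ and a middle interval. On the middle interval either $V_0=0$ or
\[
V_0=\kappa_d^2|y|^2\chi(x^-/R_d-x^+,y/R_d)\ge0.
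\]

On the end intervals, $\int\|\partial V_0\|_\infty dt\lesssim\kappa_dR_d\le1$. The higher derivatives of $V_0$ are bounded by powers of $d$, and they multiply only lower order energies. So the standard energy inequalities give the claim by induction on $J$.

On the middle interval $\Xi=\partial_++R_d\partial_-$ is a Killing field, with squared length $-2R_d-V_0\le-2R_d$. Its energy lies between constant multiples of $R_d\|\partial z\|^2_{L^2}$ and $\|\partial z\|^2_{L^2}$. Since $\Xi$ commutes with $L_{V_0}$, we obtain the desired bound for $\|\Xi^iz\|_{1,t}$, $i<J$.

On covectors annihilating $\Xi$, the symbol of $L_{V_0}$ is $(2R_d+V_0)\zeta_-^2+|\zeta_y|^2\gtrsim R_d|\zeta|^2$. So, up to terms containing $\Xi$, the operator is elliptic on the time slices with ellipticity constant $\gtrsim R_d$. Elliptic estimates then bound the remaining derivatives inductively, each step losing a power of $d$.
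\end{proof}

\section{Non-uniqueness and non-existence (Part G)}
For $n\ge n_0:=8d_0$ define
\[
S_n(x)=\big(T+2\pi n,\ Z/\ell_n,\ Y/\sqrt{\ell_n}\big),\qquad\K_n=S_n^{-1}(\K),\qquad F_n=\rho^{-3}F\circ S_n.
\]
On $\K_n$ we have
\begin{equation}\label{eq:Kn}
|x^-|\lesssim\ell_n,\qquad|y|\lesssim b_n,\qquad|\partial^\alpha S_n|\lesssim\ell_n^{-|\alpha|}.
\end{equation}
The derivatives of $S_n^{-1}$ are uniformly bounded on $\K$. If $m>n+32$, then $x^+$ is smaller everywhere on $\K_m$ than anywhere on $\K_n$.

The operator $L_*$ is homogeneous under $(Z,Y)\mapsto(\ell Z,\sqrt\ell\,Y)$. So by \eqref{eq:lens} the function $u_n^*=\rho^{-1}\Phi\circ S_n$ solves $L_{K|y|^2}u_n^*=\partial_-F_n$.

Let $u_n$ be the retarded solution of $L_{V_0}u_n=\partial_-F_n$ in the smooth space-time $\{t>0\}$, extended by zero. Iterating Lemma \ref{lem:energy} over $O(\log n)$ intervals gives, for each $J$,
\begin{equation}\label{eq:crude}
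\sup_{t\le1}\|u_n\|_{J,t}\le n^{C\log n},
\end{equation}
where $C$ depends on $J$ and $F$. For $t\ge1$ the metric is flat. Hence
\[
u:=\sum_{n\ge n_0}a_nu_n
\]
converges in $C^\infty(\R^4)$. The function $x^+$ does not decrease along future directed causal curves, and the propagation speed is less than $2$. So $u$ is supported in $\{x^+\ge0,\ |(x^1,y)|\le2t\}$.

Put $\mathcal A_m=\sum_{n\ge m}a_n\approx m^{1-\gamma}a_m$.

\begin{proposition}\label{prop:lower}
If $N$ and then $d_0$ are large, the functions
\[
\Theta_m=\big(\mathcal A_m^{-1}\rho\,\ell_m\,\partial_-u\big)\circ S_m^{-1},\qquad m\ge n_0,
\]
are bounded in $C^3(\K)$ and bounded below on $\K$ by a positive constant, uniformly in $m$.
\end{proposition}

\begin{proof}
\emph{Step 1: distant sources.} If $n<m-32$, then $u_n=0$ near $\K_m$ by causality. By \eqref{eq:crude}, the terms with $n>2m$ contribute $o(1)$ to $\Theta_m$ in $C^3$ as $m\to\infty$.

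\emph{Step 2: for $m-32\le n\le2m$ we have $\|u_n-u_n^*\|_{C^4(\K_m)}\lesssim1/m$.} Let $\chi_m=\chi(3(x^-,y)/R_{8m})$. It equals $1$ near $\K_m$ and $\K_n$. Consider the times from the beginning of $\K_n$ to the end of $\K_m$. They lie in boundedly many intervals $[t_{2d},t_d]$ with $d\approx m$. At these times $V_0=K|y|^2$ on $\supp\chi_m$. Therefore
\[
L_{V_0}(u_n-\chi_mu_n^*)=-[L_{V_0},\chi_m]u_n^*,
\]
and both $u_n$ and $\chi_mu_n^*$ vanish at earlier times.

On the support of the right side, either $|y|\gtrsim R_m$ or $|x^-|\gtrsim R_m$. In the first case $|Y|/\sqrt{\ell_n}\gtrsim R_m/b_m=m^\gamma$. In the second case $|Z|\gtrsim R_m$, because $|Z-x^-|\lesssim\kappa_mR_m^2=o(R_m)$. Then $|Z|/\ell_n\gtrsim m^\gamma$ by \eqref{eq:order}.

By Lemma \ref{lem:decay}, the right side thus has $\|\cdot\|_{6,t}$ norm $O(m^{C-\gamma N})$. The exponent $C$ comes from differentiating $\rho$, $S_n$ and $\chi_m$, and depends only on $\sigma$ and $\gamma$. Lemma \ref{lem:energy} with $J=6$ loses a further power of $m$ which is independent of $N$. For large $N$ the claim follows from Sobolev's embedding.

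\emph{Step 3: the main term.} For these $n$ let $\vartheta=\ell_m/\ell_n\in[\frac12,2^{1/\sigma}]$. Then
\[
(\rho\,\ell_m\partial_-u_n^*)\circ S_m^{-1}=\vartheta\,(\partial_Z\Phi)\big(T+2\pi(n-m),\vartheta Z,\sqrt\vartheta\,Y\big).
\]
These functions are uniformly bounded in $C^3(\K)$. For $n>m+32$ we may replace $\Phi$ by the periodic function $\Psi$ and drop the shift in $T$. As $m\to\infty$, the weights $a_n/\mathcal A_m$ with $32<n-m\le m^{1-\gamma/2}$ have total mass tending to $1$, and the other weights have total mass tending to $0$. In that range $\vartheta\to1$ uniformly.

Hence $\Theta_m$ is bounded in $C^3(\K)$ and converges uniformly to $\partial_Z\Psi$. This limit is positive on $\K$ by Proposition \ref{prop:source}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Following \eqref{eq:reverse}, let $V=V_0-V_1$, where
\[
V_1=\sum_{m\ge n_0}\frac{a_mF_m}{\partial_-u}=\sum_{m\ge n_0}\frac{a_m}{\mathcal A_m}\,\rho^{-2}\ell_m\,\Big(\frac F{\Theta_m}\Big)\circ S_m.
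\]
The sum is locally finite away from the origin. So $V$ is smooth there, and $L_Vu=0$ on $\R^4\setminus\{0\}$.

\emph{Regularity of $V$.} Let $V_{1,d}$ be the sum of the terms with $d\le m<2d$. Their supports have bounded overlap, and $a_m\mathcal A_m^{-1}\rho^{-2}\approx m^{2\gamma}$. By \eqref{eq:Kn} and Proposition \ref{prop:lower},
\begin{equation}\label{eq:V1}
|\partial^\alpha V_{1,d}|\lesssim d^{2\gamma}\ell_d^{1-|\alpha|},\qquad|\alpha|\le3.
\end{equation}
The support of $V_{1,d}$ has measure $\lesssim\ell_db_d^2\le\ell_d^{2+\sigma}$. That of $V_{0,d}$ has measure $\lesssim R_d^3$. Interpolating between $L^p$ and $W^{3,p}$, we get from \eqref{eq:V0} and \eqref{eq:V1}
\[
\|V_{0,d}\|_{W^{k,p}}\lesssim\kappa_d^2R_d^{2-s},\qquad
\|V_{1,d}\|_{W^{k,p}}\lesssim d^{2\gamma}\ell_d^{1-k+(2+\sigma)/p}.
\]
By the choice of $\gamma$ in \eqref{eq:cost}, both are summable over dyadic $d$. So $\|V\|_{W^{k,p}}\to0$ as $d_0\to\infty$. Since $k>4/p$, the function $V$ is also continuous and uniformly small.

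\emph{Proof of (1).} Since $V$ is bounded and $u$ is smooth, the equation $L_Vu=0$ holds weakly across the origin. We have $\partial_-u\ne0$ on the sets $\K_m$, which shrink to the origin. So $0\in\supp u$.

\emph{Proof of (2).} We keep the metric $g$ and reverse the time direction in the statement. Choose $t_1>0$ such that $\supp u\cap\{t\le t_1\}\subset U$. Choose $f\in C_c^\infty(U\cap\{0<t<t_1\})$ with $\jp{f,u}\ne0$, and put $t_2=\max_{\supp f}t$. Suppose that $\psi\in\mathcal D'(U)$ vanishes for $t>t_2$ and solves $L_V\psi=f$ on $U\setminus\{0\}$.

Let $\alpha(t)$ be a cut-off equal to $1$ near $\{t\le t_2\}$ and to $0$ for $t\ge t_1$. Let $\theta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Testing the equation for $\psi$ with $\alpha\,\theta(x^+/\varepsilon)u$ gives
\[
\jp{f,\theta(x^+/\varepsilon)u}=-2\jp{\psi,\alpha\,\varepsilon^{-1}\theta'(x^+/\varepsilon)\partial_-u}.
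\]
The function $u$ is smooth and vanishes for $x^+\le0$. So the test function on the right tends to $0$ in $C_c^\infty(U)$ as $\varepsilon\to0$. The left side tends to $\jp{f,u}\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curv}]
For $k=2$ and $p\ge2$, \eqref{eq:kstar} shows that $2\gtrless k_*(p)$ if and only if $4p^2-11p+3\gtrless0$, that is, $p\gtrless p_*$.

Let $p>p_*$. We use the theorem of Reintjes and Temple \cite{RT}. In dimension four and for $2<p<\infty$, a connection in $L^{2p}$ with curvature in $L^p$ can locally be brought into $W^{1,p}$ by a change of coordinates with Jacobian in $W^{1,2p}$. In the new coordinates $g\in W^{2,p}$, so Theorem \ref{thm:pos} applies. Its statement (1) is invariant under $C^1$ changes of coordinates.

For $p<p_*$ apply Theorem \ref{thm:neg} with $k=2$, and note that $W^{2,p}_{loc}\subset W^{1,2p}_{loc}$.
\end{proof}

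\begin{remark}
The bounds $R_d^3$ and $\ell_db_d^2$ for the supports also hold on each time slice. Taking $p=2$ and $2<k<k_*(2)$, we obtain examples in which $\sup_t\|\mathrm{Riem}(t)\|_{L^2(\R^3)}$ is arbitrarily small. On \emph{vacuum} space-times with bounded $L^2$ curvature, Klainerman, Rodnianski and Szeftel \cite{KRS} do control the linear wave equation. The examples show that the curvature bound alone would not suffice for this.
\end{remark}

\section{Possible generalizations}
The endpoint $k=k_*(p)$ is not decided here, and neither is the threshold for $p<2$.

For $k_*(p)<k\le1+3/p$ we have proved existence in $H^{1/2}$ and uniqueness in $H^1$. We do not claim that $H^{1/2}$ solutions are unique, nor that smooth sources always produce solutions of finite energy. It would be interesting to know whether the limit points in Theorem \ref{thm:model}(1) can depend on the regularization when no solution of finite energy exists.

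Finally, no field equation or energy condition is imposed on the metrics in Theorem \ref{thm:neg}. Whether Einstein's equations lower the threshold all the way to the scaling exponent remains open.

\begin{thebibliography}{99}
\bibitem{Cl} C.~J.~S. Clarke, \emph{Generalized hyperbolicity in singular spacetimes}, Class. Quantum Grav. 15 (1998), 975--984.
\bibitem{CDS} F. Colombini, E. De Giorgi and S. Spagnolo, \emph{Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps}, Ann. Scuola Norm. Sup. Pisa 6 (1979), 511--559.
\bibitem{CDFM} F. Colombini, D. Del Santo, F. Fanelli and G. M\'etivier, \emph{A well-posedness result for hyperbolic operators with Zygmund coefficients}, J. Math. Pures Appl. 100 (2013), 455--475.
\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo, \emph{Non-uniqueness in hyperbolic Cauchy problems}, Ann. of Math. 126 (1987), 495--524.
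\bibitem{CL} F. Colombini and N. Lerner, \emph{Hyperbolic operators with non-Lipschitz coefficients}, Duke Math. J. 77 (1995), 657--698.
\bibitem{CM} F. Colombini and G. M\'etivier, \emph{The Cauchy problem for wave equations with non Lipschitz coefficients}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 177--220.
\bibitem{GT} R. Geroch and J. Traschen, \emph{Strings and other distributional sources in general relativity}, Phys. Rev. D 36 (1987), 1017--1031.
\bibitem{GMS} J.~D.~E. Grant, E. Mayerhofer and R. Steinbauer, \emph{The wave equation on singular space-times}, Comm. Math. Phys. 285 (2009), 399--420.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{Ka} S. Kaplan, \emph{Abstract boundary value problems for linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa 20 (1966), 395--419.
\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015), 91--216.
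\bibitem{KRSV} M. Kunzinger, M. Reintjes, R. Steinbauer and I. Vega-Gonz\'alez, \emph{The Hawking singularity theorem for H\"older continuous metrics with $L^p$-bounded curvature}, arXiv:2604.27023.
\bibitem{Ma} E. Mayerhofer, \emph{The wave equation on singular space-times}, dissertation, University of Vienna, 2006, arXiv:0802.1616.
\bibitem{Ni} U. Niederer, \emph{The maximal kinematical invariance group of the harmonic oscillator}, Helv. Phys. Acta 46 (1973), 191--200.
\bibitem{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.
\bibitem{RT} M. Reintjes and B. Temple, \emph{On the optimal regularity implied by the assumptions of geometry I: connections on tangent bundles}, Methods Appl. Anal. 29 (2022); summarized in arXiv:2202.09535.
\bibitem{SV} Y. Sanchez Sanchez and J.~A. Vickers, \emph{Generalised hyperbolicity in spacetimes with Lipschitz regularity}, J. Math. Phys. 58 (2017), 022502.
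\bibitem{SS} H.~F. Smith and C.~D. Sogge, \emph{On Strichartz and eigenfunction estimates for low regularity metrics}, Math. Res. Lett. 1 (1994), 729--737.
\bibitem{ST} H.~F. Smith and D. Tataru, \emph{Sharp counterexamples for Strichartz estimates for low regularity metrics}, Math. Res. Lett. 9 (2002), 199--204.
\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002), 419--442.
\bibitem{VW} J.~A. Vickers and J.~P. Wilson, \emph{Generalized hyperbolicity in conical spacetimes}, Class. Quantum Grav. 17 (2000), 1333--1360.
\end{thebibliography}
\end{document}
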